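\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ASp}{ASp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Prescribing the Finite Colourings of a Knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A colouring of a knot is a homomorphism of its group onto another group. For every $N$, we determine which systems of colourings by groups of order at most $N$ belong to a knot in $S^3$. In particular, we characterize the profinite groups which are limits of knot groups. The only constraints are normal generation by a meridian, Poincar\'e duality, and a parity law for symplectic modules. The proof removes unwanted colourings by surgery around $\pm1$--framed unknots in the kernel of a given colouring.
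\end{abstract}
\maketitle

\section{Introduction}

\subsection{Preamble}

A \emph{$G$--colouring} of a knot $K\subset S^3$ is a surjection $\rho$ from its group $\pi$ onto $G$. A finite group colours some knot if and only if it is normally generated by one element \cite{GA,Joh}. But the colourings of a single knot are not independent. For example, every $S_3$--colouring lifts to an $S_4$--colouring \cite{Per}. What other laws of this kind are there? Given two finite lists of finite groups, when is there a knot which is coloured by every group on the first list and by none on the second?

In this paper we find all of the laws (Theorems \ref{T:profinite} and \ref{T:finite}). Kervaire characterized the groups of high-dimensional knots algebraically \cite{Ker}. Our result is a characterization of classical knot groups, to the extent that they can be seen in finitely many finite groups at a time.

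Our tool is the surgery of coloured knots studied by Moskovich \cite{Mos}. A \emph{null-twist} is $\pm1$ surgery around an unknot which lies in $\ker\rho$ and has linking number zero with $K$. It turns $(K,\rho)$ into another $G$--coloured knot in $S^3$. Moskovich looks for simple base-knots in each surgery equivalence class of $G$--coloured knots, for metabelian $G$. We allow any finite $G$, and we look for base-knots which are simple in the sense that $\rho$ has no unnecessary lifts (Theorem \ref{T:surgery}).

\subsection{Technical summary}\label{SS:summary}

For a group $\Gamma$, let $\Gamma_N$ be its quotient by the intersection of all normal subgroups of index at most $N$. If $\Gamma$ is profinite then we use open subgroups, and all homomorphisms and cochains are continuous. The finite group $\pi_N$ records all colourings of $K$ by groups of order at most $N$, and the relations between them. Call a profinite group $\Gamma$ a \emph{limit of knot groups} if for each $N$ there is a knot in $S^3$ with $\pi_N\cong\Gamma_N$.

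Commuting elements $m,l\in G$ define a map from the torus $T=S^1\times S^1$ to $BG$. Write $H_*(G,T)$ and $H^*(G,T;V)$ for the relative groups of this map. A \emph{marking} of $G$ is a triple $(m,l,\tau)$ with $\tau\in H_3(G,T;\Z)$ and $\partial\tau=[T]$. A marking of a profinite group is a compatible system of markings of its finite quotients. A coloured knot induces a marking, given by the images of its meridian $\mu$, of its zero-framed longitude $\lambda$, and of the fundamental class of its exterior.

Let $V$ be a finite simple $G$--module. Dimensions, determinants, and the dual $V^\vee$ are taken over the finite field $\kappa=\End_G(V)$. Call $V$ \emph{symplectic} if it has an invariant nondegenerate alternating $\kappa$--bilinear form. Let $V^l$ be the subspace fixed by $l$, and let $H^1_l(G;V)$ be the space of classes of cocycles $x$ with $x(l)\in(l-1)V$. Consider the following conditions on a marked group $G$ and a module $V$.

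\begin{enumerate}[(C1)]
\item $\dim H^1(G;V)-\dim H^0(G;V)=\dim H^1(G,T;V^\vee)$.
\item For each nonzero $\alpha\in H^2(G;V)$ there is an $x\in H^1(G,T;V^\vee)$ with $\langle\alpha\smile x,\tau\rangle\neq0$.
\item If $V$ is symplectic of odd characteristic, then
\[(-1)^{\dim H^1_l(G;V)}=\det\bigl(-m\mid V^l\bigr).\]
\item If $V$ is symplectic of characteristic $2$, and the action of $G$ lifts to the affine symplectic group $\ASp(V)$, then $\dim H^1(G;V)\equiv\varepsilon_V(\tau)\bmod 2$.
\end{enumerate}

The group $\ASp(V)$ and the computable bordism invariant $\varepsilon_V$ are defined in Section \ref{S:parity}.

\begin{thm}\label{T:profinite}
Let $\Gamma$ be a profinite group with finitely many open subgroups of each index. Then $\Gamma$ is a limit of knot groups if and only if it has a marking $(m,l,\tau)$ such that:
\begin{itemize}
\item $m$ topologically normally generates $\Gamma$, the abelianization of $\Gamma$ is $\widehat\Z$, and $l$ vanishes in the abelianization;
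\item \textup{(C1)--(C4)} hold for every finite simple $\Gamma$--module.
\end{itemize}
Moreover, given such a marking, the isomorphisms $\pi_N\cong\Gamma_N$ may be chosen to respect markings.
\end{thm}

Theorem \ref{T:finite} is the version for a fixed $N$, and has only finitely many conditions. It gives an algorithm which decides whether a proposed table of numbers of colourings, by all groups of order at most $N$, belongs to a knot (Corollary \ref{C:algorithm}). We also show that colourings by non-abelian simple groups may be prescribed freely (Corollary \ref{C:simple}).

To construct the knots, start with any coloured knot which induces the desired marking. An unwanted colouring of least order gives a lift of $\rho$ to an extension of $G$, whose kernel is either a simple module or a power of a non-abelian simple group. We remove lifts of the first kind by twisting around curves with prescribed equivariant self-linking. We remove lifts of the second kind by regluing a planar surface along a pure braid. The braid is chosen so that it destroys a given lift, creates no lifts of the kinds already treated, and preserves twisted cohomology.

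\subsection{Comparison with the literature}

The closest work is that of Sawin and Wood \cite{SW}, who characterized the limits of fundamental groups of closed oriented $3$--manifolds. The formulation of Theorem \ref{T:profinite} is modelled on theirs. Conditions (C1) and (C2) are relative forms of their duality conditions, and the role of parity and of $\ASp(V)$ was discovered by them. Their existence proof computes the limiting distribution of the groups of the random Heegaard splittings of Dunfield and Thurston \cite{DT}. It treats neither a boundary nor the requirement that a filling be $S^3$. We use their parity theorem, but not their existence theorem. Our construction is by surgery and is not probabilistic.

For knots, the existence of one colouring with given meridian and longitude was settled by Johnson and Livingston \cite{JL}, and metabelian colourings were analysed by Hartley \cite{Har}. Bordism methods for coloured manifolds and knots appear in \cite{CGO,LW,Mos}, and recently in \cite{KO}. Lemma \ref{L:realize} is an argument of this standard type. Our use of self-crossing changes of a surgery curve descends from Levine's realization of Alexander polynomials \cite{Lev}.

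Kuperberg and Samperton \cite{KS} build knots in which they control the colourings by one simple group with meridian in one conjugacy class, while excluding non-cyclic colourings with meridian in a smaller class. Section \ref{S:nonabelian} borrows from them the use of plats and the comparison of class sizes. Its main input is the full-monodromy theorem of Roberts and Venkatesh \cite{RV}, which depends on the classification of finite simple groups.

\subsection{Contents of this paper}

Section \ref{S:prelim} realizes markings by knots and collects consequences of duality. Section \ref{S:parity} proves the parity laws. Sections \ref{S:abelian} and \ref{S:nonabelian} remove the two kinds of lift. Section \ref{S:main} assembles the main theorems, Section \ref{S:apps} applies them, and Section \ref{S:questions} lists what remains open.

\section{Preliminaries}\label{S:prelim}

Until Section \ref{S:main}, $G$ is a finite group. The exterior of $K$ is $E$, and we identify $\partial E$ with $T$ using $\mu$ and $\lambda$.

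\subsection{Realizing a marking}

A \emph{$G$--coloured manifold} is a compact connected oriented $3$--manifold $X$ with $\partial X=T$, together with a surjection $\pi_1X\to G$. It induces a marking of $G$. Integral surgery around curves in the kernel of the colouring preserves the marking, because its trace is a bordism over $BG$ relative to $T$. After a null-twist $\lambda$ is still null-homologous, so null-twists preserve the marking of a coloured knot. By the exact sequence
\begin{equation}\label{E:torsor}
0\to H_3(G)\to H_3(G,T)\to H_2(T)\to H_2(G),
\end{equation}
two markings with the same $(m,l)$ differ by an element of the finite group $H_3(G)$.

\begin{defn}
A marking $(m,l,\tau)$ of $G$ is \emph{admissible} if $m$ normally generates $G$, if $l\in[G,G]$, and if it is the image of a marking $((m,1),(l,0),\tau^+)$ of
\[G^+=\bigl\{(g,k)\in G\times\Z/|G|^2\ \bigm|\ g\in m^k[G,G]\bigr\}.\]
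\end{defn}

\begin{lem}\label{L:realize}
A marking is induced by a $G$--coloured knot in $S^3$ if and only if it is admissible.
\end{lem}

\begin{proof}
A colouring of a knot lifts to $G^+$ by taking the linking number with the knot as second coordinate. This proves necessity.

For the converse, recall that oriented bordism agrees with homology in degrees $2$ and $3$. By \eqref{E:torsor} the map $T\to BG^+$ bounds a $3$--manifold. Taking connected sums with closed manifolds over $BG^+$, we obtain a $G^+$--coloured manifold $X$ which induces $\tau^+$. Fill $X$ by a solid torus with core $K$, whose meridian is the first circle of $T$. The resulting closed manifold contains a framed link $J\subset X$ on which surgery gives $S^3$ \cite{Lic}.

Pushing a finger of a component of $J$ across $K$ is an isotopy in the closed manifold. It multiplies the colour of that component by any chosen conjugate of $(m,1)^{\pm1}$. These conjugates generate $G^+$, so we may assume that $J$ lies in the kernel. Surgery on $J$ gives a coloured knot in $S^3$ with the required marking, except that the second circle of $T$ is $\lambda\mu^f$ for some integer $f$.

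The second coordinate of $G^+$ shows that $|G|^2$ divides $f$. Now project to $G$. The automorphism $\mu\mapsto\mu$, $\lambda\mapsto\lambda\mu^{|G|}$ of $\pi_1T$ commutes with the map to $G$, and so acts on $H_3(G,T)$. It acts trivially on $H_3(G)$ and on $H_2(T)$. As $|G|$ annihilates $H_3(G)$, its $|G|$th power acts trivially. Thus replacing $\lambda\mu^f$ by $\lambda$ does not change the marking of $G$.
\end{proof}

\subsection{Defects}

We identify $H^1(G,T;V)$ with the space of cocycles $G\to V$ which vanish on $m$ and $l$. Let $X$ be a $G$--coloured manifold and $V$ a simple $G$--module. Then $H^1(G;V)$ injects into $H^1(X;V)$, and we define the \emph{defect}
\[d_V=\dim H^1(X;V)-\dim H^1(G;V).\]
It vanishes if and only if every cocycle $\pi_1X\to V$ factors through $G$. Let $L_V$ be the image of $H^1(G;V)$ in $H^1(T;V)$.

We use two standard facts about a compact oriented $3$--manifold $X$. The map $H^2(\pi_1X;V)\to H^2(X;V)$ is injective. The images of $H^1(X;V)$ and of $H^1(X;V^\vee)$ in the cohomology of $\partial X$ are each other's annihilators under the cup product.

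\begin{lem}\label{L:defect}
If $d_V=d_{V^\vee}=0$, then $G$ satisfies \textup{(C1)} for $V$. If $G$ satisfies \textup{(C1)} for $V$ and for $V^\vee$, then:
\begin{enumerate}
\item $d_V=d_{V^\vee}$;
\item the image of $H^1(X;V)$ in $H^1(T;V)$ is $L_V$, and $L_V^\perp=L_{V^\vee}$.
\end{enumerate}
\end{lem}

\begin{proof}
Duality and $\chi(X)=0$ give
\[\dim H^1(X;V)-\dim H^0(X;V)=\dim H^2(X;V)=\dim H^1(X,T;V^\vee).\]
Set $d'_V=\dim H^1(X,T;V)-\dim H^1(G,T;V)$. Then (C1) for $V$ says that $d_V=d'_{V^\vee}$. The map
\[H^1(X,T;V)/H^1(G,T;V)\longrightarrow H^1(X;V)/H^1(G;V)\]
is injective, since a cocycle which is cohomologous to one from $G$ itself comes from $G$. So $0\leq d'_V\leq d_V$, which proves the first claim. Under the second hypothesis,
\[d_V=d'_{V^\vee}\leq d_{V^\vee}=d'_V\leq d_V.\]
Hence the injection above is onto, and both assertions follow.
\end{proof}

\subsection{Fibred knots}

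\begin{lem}\label{L:fibred}
For each knot and each $N$, there is a fibred knot with the same triple $(\pi_N,\mu,\lambda)$.
\end{lem}

\begin{proof}
Write the knot as the closure of a braid $\sigma$, so that $\pi$ is a quotient of the free group on the meridians of its strands. The full twist $\Delta^2$ acts on this free group by conjugation by the product $\omega$ of the generators. Let $k$ be a multiple of $N!$. The closures of $\sigma$ and of $\sigma\Delta^{2k}$ then impose the same conditions on a homomorphism to a group of order at most $N$. Their longitudes differ by insertions of powers of $\omega^k$ and of $\mu^k$. For large $k$ the braid $\sigma\Delta^{2k}$ is positive, so its closure is fibred \cite{Sta}.
\end{proof}

\section{Parity}\label{S:parity}

In this section $V$ is a symplectic simple $G$--module with form $h$.

\subsection{Odd characteristic}

\begin{prop}\label{P:sign}
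If $V$ has odd characteristic, then every $G$--coloured knot satisfies
\[(-1)^{\dim H^1_\lambda(\pi;V)}=\det\bigl(-\mu\mid V^\lambda\bigr).\]
\end{prop}

\begin{proof}
By Lemma \ref{L:fibred} with $N=|V||G|$, we may assume that the knot is fibred. Let $F=[\pi,\pi]$ be the free fundamental group of the fibre. If $F$ acted trivially then $V$ would have dimension one. So the invariants $V^F$ vanish, and dually so do the coinvariants $V_F$. Restriction to the boundary of the fibre gives a $\mu$--equivariant exact sequence
\[0\to U\to H^1(F;V)\to V_\lambda\to0,\]
which defines $U$. Since $H^1(\pi;V)=H^1(F;V)^\mu$, we have $H^1_\lambda(\pi;V)=U^\mu$.

The cup product and $h$ give a nondegenerate symmetric form on $U$, which is preserved by $\mu$. An isometry $u$ of such a form has determinant $(-1)^{\operatorname{rank}(u-1)}$. Therefore
\[(-1)^{\dim U^\mu}=\det(-\mu\mid U).\]

Evaluation on a basis of $F$ identifies the space of cocycles $Z^1(F;V)$ with a power of $V$. A Nielsen move changes this identification by a map of determinant $1$, because $\dim V$ is even and $\pi$ acts on $V$ with determinant $1$. The action of $\mu$ is $(\mu x)(y)=\mu\cdot x(\mu^{-1}y\mu)$, so $-\mu$ has determinant $1$ on $Z^1(F;V)$. It also has determinant $1$ on the coboundaries, which form a copy of $V$, and hence on $H^1(F;V)$. Finally, $V_\lambda$ is dual to $V^\lambda$, so
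\[\det(-\mu\mid U)=\det(-\mu\mid V_\lambda)^{-1}=\det(-\mu\mid V^\lambda).\qedhere\]
\end{proof}

\subsection{Characteristic two}

Let $\Tr\colon\kappa\to\F_2$ be the trace. Choose a biadditive map $f\colon V\times V\to2\Z/4\Z$ with $f(u,v)-f(v,u)=2\Tr h(u,v)$. It is the cocycle of a central extension of $V$ by $\Z/4$. The group $\ASp(V)$ consists of the automorphisms of this extension which fix $\Z/4$ and are $\kappa$--linear on $V$ \cite{GH,SW}. Explicitly, its elements are pairs $(g,a)$ with $g\in\Sp(V)$ and $a\colon V\to\Z/4$, such that
\begin{equation}\label{E:ASp}
a(u+v)-a(u)-a(v)=f(gu,gv)-f(u,v).
\end{equation}
The product is $(g,a)(g',a')=(gg',a'+a\circ g')$. This group is an extension of $\Sp(V)$ by $\Hom(V,2\Z/4\Z)\cong V^\vee\cong V$.

\begin{lem}\label{L:heis}
Let $(K,\rho)$ be a $G$--coloured knot.
\begin{enumerate}
\item The action of $\pi$ on $V$ lifts to a homomorphism $\pi\to\ASp(V)$, which we write as $g\mapsto(g,a_g)$.
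\item Let $\gamma\subset E$ be a framed curve in $\ker\rho$, with exterior $X\subset E$. Let $x\colon\pi_1X\to V$ be a cocycle which vanishes on $\pi_1T$. Let $u$ and $v$ be its values on the meridian and on the longitude of $\gamma$. Then, for any lift as in \textup{(1)},
\[2\Tr h(u,v)=a_\gamma(u).\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose any $a_g$ satisfying \eqref{E:ASp}, for each $g\in\pi$. The functions $\alpha(g,k)=a_k+a_g\circ k-a_{gk}$ are additive, and $(g,k)\mapsto\alpha(g,k)\circ(gk)^{-1}$ represents the obstruction $[\alpha]\in H^2(\pi;V^\vee)$ to a lift. For a cocycle $x$ with values in $V$, define a $\Z/4$--valued cochain
\[\theta_x(g,k)=f\bigl(x(g),g\,x(k)\bigr)+a_g\bigl(x(k)\bigr).\]
Expanding with $x(gk)=x(g)+g\,x(k)$ and \eqref{E:ASp} gives
\begin{equation}\label{E:theta}
\delta\theta_x(g,k,j)=\alpha(g,k)\bigl(x(j)\bigr).
\end{equation}
If $x$ vanishes on $\pi_1T$, then so does $\theta_x$. Hence $\langle[\alpha]\smile x,[E,T]\rangle\in2\Z/4\Z$ is zero for each $x\in H^1(E,T;V)$. By duality $[\alpha]=0$, which proves (1).

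For (2), pull the lift back to $\pi_1X$. Now $\alpha=0$, so $\theta_x$ is a cocycle by \eqref{E:theta}. It vanishes on $T$, and so it evaluates to zero on the other boundary torus of $X$. The meridian of $\gamma$ is trivial in $\pi$ and its longitude is $\gamma$. This evaluation is therefore $f(u,v)-f(v,u)-a_\gamma(u)$.
\end{proof}

\subsection{Even modules}\label{SS:even}

\begin{defn}
A simple $G$--module is \emph{even} if it is symplectic, and either its characteristic is odd or the action of $G$ lifts to $\ASp(V)$.
\end{defn}

We recall \cite[Theorem 1.1 (3), (4)]{SW}. Let $M$ be a closed oriented $3$--manifold with a surjection $\pi_1M\to G$, and let $V$ be even. In odd characteristic, $\dim H^1(M;V)$ is even. In characteristic $2$ it is congruent modulo $2$ to $\int_Mc_V$, for a universal class $c_V\in H^3(\ASp(V);\F_2)$.

\begin{lem}\label{L:glue}
Let $V$ be even. For $G$--coloured manifolds $X$ which induce a given marking satisfying \textup{(C1)} for $V$, the parity of $\dim H^1(X;V)$ is independent of $X$.
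\end{lem}

\begin{proof}
Given two such manifolds, let $M=X\cup_T-X'$. Its class in $H_3(G)$ is zero by \eqref{E:torsor}, so $\dim H^1(M;V)$ is even. By Lemma \ref{L:defect}, the Mayer--Vietoris sequence gives
\[0\to H^0(T;V)\to H^1(M;V)\to H^1(X;V)\oplus H^1(X';V)\to L_V\to0.\]
The outer terms have the same dimension, namely $\frac12\dim H^1(T;V)$.
\end{proof}

Denote this parity by $\varepsilon_V(\tau)$. It is defined for admissible markings which satisfy (C1) for $V$, and (C4) is only ever imposed on these. It may be computed from any one coloured manifold which induces the marking. For a profinite group $\Gamma$ we evaluate it on $\Gamma_N$ for any sufficiently large $N$. The choice does not matter, because a manifold which induces the marking of $\Gamma_{N+1}$ also induces that of $\Gamma_N$.

\begin{cor}\label{C:parity}
Let $(K,\rho)$ be a $G$--coloured knot, and let $V$ be an even module for which $G$ satisfies \textup{(C1)}. Then $d_V$ is even if and only if $G$ satisfies \textup{(C3)} and \textup{(C4)} for $V$.
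\end{cor}

\begin{proof}
In characteristic $2$ this is the definition of $\varepsilon_V$. In odd characteristic, Lemma \ref{L:defect} shows that $H^1(\pi;V)$ and $H^1(G;V)$ have the same restrictions to $\lambda$. So $d_V=\dim H^1_\lambda(\pi;V)-\dim H^1_l(G;V)$, and Proposition \ref{P:sign} applies.
\end{proof}

\section{Lifts with abelian kernel}\label{S:abelian}

\subsection{Result statement}

Fix a $G$--coloured knot $(K,\rho)$ and a finite set $\cV$ of isomorphism classes of nontrivial simple $G$--modules, closed under duality. Assume throughout this section that $G$ satisfies (C1) for every $V\in\cV$.

\begin{prop}\label{P:abelian}
Null-twists preserve $d_V\bmod2$ for each even $V\in\cV$. By a sequence of null-twists we can arrange that $d_V\leq1$ for each even $V\in\cV$, and that $d_V=0$ for every other $V\in\cV$.
\end{prop}

\subsection{Choosing a curve}

Let $\Hom_G(\ker\rho,V)$ be the space of homomorphisms which are equivariant for conjugation by $\pi$. Restriction of cocycles identifies $H^1(\pi;V)/H^1(G;V)$ with a subspace $Z_V$ of it, of dimension $d_V$.

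\begin{lem}\label{L:curve}
For each $V\in\cV$, choose a linear map $\Hom_G(\ker\rho,V)\to V$. There is an element $\gamma\in[\pi,\ker\rho]$ such that each of these maps is evaluation at $\gamma$.
\end{lem}

\begin{proof}
The spaces $\Hom_G(\ker\rho,V)$ are finite, as $\ker\rho$ is finitely generated. Evaluation is an equivariant map from $\ker\rho$ to the semisimple module
\[A=\bigoplus_{V\in\cV}\Hom_\kappa\bigl(\Hom_G(\ker\rho,V),V\bigr).\]
A nonzero module map $A\to V$ is evaluation at a nonzero element of $\Hom_G(\ker\rho,V)$, so it cannot vanish on the image of $\ker\rho$. Thus $\ker\rho$ maps onto $A$. As $A$ has no trivial summand, $[\pi,\ker\rho]$ also maps onto $A$.
\end{proof}

\subsection{The effect of a null-twist}

Let $\gamma\subset E$ be an embedded curve in $\ker\rho$, joined to the basepoint by a path. Let $X\subset E$ be its exterior and $T_\gamma$ the new boundary torus. Evaluation on the meridian and on the zero-framed longitude of $\gamma$ identifies $H^1(T_\gamma;V)$ with $V\oplus V$. Let $\Lambda_V\subset V\oplus V$ be the image of $H^1(X;V)$, and write its elements as $(u,v)$.

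Classes from $G$ vanish on $T_\gamma$. So the image of $H^1(X;V)$ in $H^1(T;V)\oplus H^1(T_\gamma;V)$ contains $L_V\oplus0$, and it annihilates $L_{V^\vee}\oplus0$. By Lemma \ref{L:defect} this image is $L_V\oplus\Lambda_V$. Consequently each element of $\Lambda_V$ comes from a cocycle which vanishes on $\pi_1T$, and
\begin{equation}\label{E:lagr}
\Lambda_V^\perp=\Lambda_{V^\vee}\quad\text{for the pairing}\quad\langle u,v'\rangle-\langle v,u'\rangle.
\end{equation}

Set $R_V=\{v\mid(0,v)\in\Lambda_V\}$. This is the image of $Z_V$ under evaluation at $\gamma$. By \eqref{E:lagr}, the projection of $\Lambda_V$ to the first coordinate is $R_{V^\vee}^\perp$. For a sign $\eta=\pm1$ we may thus define
\[b_V\colon R_{V^\vee}^\perp\times R_V^\perp\to\kappa,\qquad b_V(u,u')=\langle v+\eta u,u'\rangle\quad\text{where }(u,v)\in\Lambda_V.\]
Again by \eqref{E:lagr}, $b_{V^\vee}$ is the transpose of $b_V$. Write $\ker b_V$ for the left kernel.

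\begin{lem}\label{L:effect}
Surgery around $\gamma$ with framing $\eta$ changes $d_V$ to
\[d_V-\dim R_V+\dim\ker b_V.\]
\end{lem}

\begin{proof}
Before the surgery, the first cohomology is the subspace $u=0$ of $H^1(X;V)$. Afterwards it is the subspace $v+\eta u=0$. Both contain the kernel of $H^1(X;V)\to\Lambda_V$. The respective quotients are $R_V$ and $\{u\mid(u,-\eta u)\in\Lambda_V\}$, and the latter is $\ker b_V$.
\end{proof}

Let $I\subset\Z[G]$ be the augmentation ideal, and let $a\mapsto\bar a$ be the involution of $\Z[G]$ which inverts the elements of $G$.

\begin{lem}\label{L:crossing}
For each $a\in I$, the curve $\gamma$ is homotopic in $E$ to a curve which is unknotted in $S^3$, and for which every $\Lambda_V$ is replaced by
\[\bigl\{(u,\,v+(a+\bar a)u)\bigm|(u,v)\in\Lambda_V\bigr\}.\]
\end{lem}

\begin{proof}
Change a self-crossing of $\gamma$ inside a ball $B$ disjoint from $K$. Call the colour $g\in G$ of the loop which runs along $\gamma$ from the first strand to the second the \emph{label} of the crossing change.

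The local system is trivial on $B\smallsetminus\gamma$. Whichever strand is on top, a class on $B\smallsetminus\gamma$ is given by its values on the two meridians, and restriction to $\partial B\smallsetminus\gamma$ is injective with the same image. So the Mayer--Vietoris sequence identifies $H^1(X;V)$ before and after the change, preserving $u$. The longitude passes through $B$ twice, and each time it gains a meridian of the other strand. Transported along $\gamma$, these meridians have values $g^{-1}u$ and $gu$. The self-linking number changes by $\pm2$. After we restore the zero framing, $v$ has changed by $\pm(g+g^{-1}-2)u$.

Clasping a finger of $\gamma$ with $\gamma$ realizes any label and either sign. Since $I$ is spanned by the elements $g-1$, we obtain the required change of $\Lambda_V$.

Now unknot $\gamma$ by further crossing changes. Regard each one as a clasp at the end of a finger. Moving the finger across $K$ has no effect on the resulting knot type of $\gamma$ in $S^3$, but it changes the label arbitrarily, because the colours of the meridians of $K$ generate $G$. So we may give all of these crossing changes the label $1$, and then they do not alter $\Lambda_V$.
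\end{proof}

\subsection{Proof of Proposition \ref{P:abelian}}

Lemma \ref{L:crossing} leaves $R_V$ unchanged, and adds
\[\langle au,u'\rangle+\langle u,au'\rangle\]
to $b_V(u,u')$. By the density theorem $\Z[G]$ maps onto $\prod_{V\in\cV}\End_\kappa(V)$. The image of $I$ is an ideal which is nonzero in each simple factor, so $I$ also maps onto this product. We may therefore adjust the forms $b_V$ independently for different pairs $\{V,V^\vee\}$.

A self-dual simple module carries an invariant nondegenerate form $h$ which is symmetric, alternating, or Hermitian for a nontrivial involution of $\kappa$. In characteristic $2$ a symmetric $h$ is alternating, because the invariant additive function $h(v,v)$ vanishes on $IV=V$. Using $h$, regard $b_V$ as the form $h(v+\eta u,u')$ on $R_V^\perp\subset V$. By \eqref{E:lagr} it has the same symmetry as $h$. There are four cases.

\begin{enumerate}[\bf (i)]
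\item \emph{$V$ is not self-dual.} We can add any pairing to $b_V$. So we can make it nondegenerate if $\dim R_V=\dim R_{V^\vee}$.
\item \emph{$h$ is Hermitian, or is symmetric in odd characteristic.} We can add any form of the same type, so we can make $b_V$ nondegenerate.
\item \emph{$V$ is even.} Then $b_V$ is alternating. This is clear in odd characteristic. In characteristic $2$, apply Lemma \ref{L:heis} to a lift which factors through $G$. It gives $\Tr h(u,v)=0$ for all $(u,v)\in\Lambda_V$, and scaling by $\kappa$ gives $h(u,v)=0$. We can add any alternating form, so we can make $b_V$ nondegenerate if $\dim R_V$ is even.
\item \emph{$V$ is symplectic but not even.} The characteristic is $2$, the form $b_V$ is symmetric, and we can add any alternating form. If $b_V$ is alternating, we can make it nondegenerate when $\dim R_V$ is even. If it is not, we can always make it nondegenerate: choose a basis with $b_V(e_i,e_i)\neq0$ for all $i$, and clear the off-diagonal entries.
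\end{enumerate}

In case (iii), $\dim\ker b_V\equiv\dim R_V^\perp\equiv\dim R_V\bmod2$. By Lemma \ref{L:effect}, null-twists preserve the parity of $d_V$.

Now suppose that some $d_V$ is larger than the proposition allows. Use Lemma \ref{L:curve} to choose $\gamma\in[\pi,\ker\rho]$ with $R_{V'}=0$ for all $V'\in\cV$ other than $V$ and $V^\vee$, and with the following values on $V$ and $V^\vee$.

In cases (i) and (ii) take $\dim R_V=\dim R_{V^\vee}=1$, which is possible since $d_V=d_{V^\vee}$. In cases (iii) and (iv) take $\dim R_V=2$ if $d_V\geq2$.

There remains case (iv) with $d_V=1$. The lift of Lemma \ref{L:heis} restricts to an element $w\colon\gamma\mapsto a_\gamma$ of $\Hom_G(\ker\rho,V)$. If $w$ were the restriction of a cocycle on $\pi$, then subtracting that cocycle would give a lift which factors through $G$. So $w\notin Z_V$, and Lemma \ref{L:curve} lets us prescribe $a_\gamma$ independently of $R_V$. Take $\dim R_V=1$, and take $a_\gamma$ to be nonzero on the nonzero space $R_V^\perp$. By Lemma \ref{L:heis}, $b_V$ is not alternating.

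In every case, Lemma \ref{L:crossing} now replaces $\gamma$ by an unknot for which all the forms $b_{V'}$ with $V'\in\cV$ are nondegenerate. By Lemma \ref{L:effect}, the null-twist around it lowers $d_V$ and raises no defect in $\cV$. Induction on $\sum_{V\in\cV}d_V$ completes the proof.\qed

\section{Lifts with non-abelian kernel}\label{S:nonabelian}

\subsection{Result statement}

Let $\cE$ be a finite set of surjections $H\to G$ of finite groups, the kernel of each being a positive power of a non-abelian simple group $S_H$. In this section, a \emph{lift} of $\rho$ to $H$ means a surjection $\pi\to H$ whose composite with $H\to G$ is $\rho$.

\begin{prop}\label{P:nonabelian}
Every $G$--coloured knot is related by null-twists to one whose colouring has no lift to any member of $\cE$, and which has the same defect $d_V$ for every simple $G$--module $V$.
\end{prop}

\subsection{Review of Hurwitz monodromy}

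Let $S$ be a non-abelian finite simple group, and let $C_1,\ldots,C_s$ be distinct nontrivial conjugacy classes. Consider the tuples which generate $S$, which have product $1$, and which consist of $\nu_i$ entries from each $C_i$ in prescribed positions. Take these tuples modulo the automorphisms of $S$ which preserve each $C_i$. The braids which respect the prescribed positions act on this set by the Hurwitz action.

\begin{prop}[Roberts--Venkatesh {\cite[Theorem 5.1 and Section 4.5]{RV}}]\label{P:RV}
There is a $\delta>0$ such that, whenever $\min_i\nu_i$ is sufficiently large, every orbit $\Omega$ has at least $\delta\prod_i|C_i|^{\nu_i}$ elements, and the permutation group induced on $\Omega$ contains $\Alt(\Omega)$.
\end{prop}

The lower bound follows from their asymptotic mass formula for tuples with a given lifting invariant.

\subsection{Choosing a braid}\label{SS:braid}

Fix integers $c,q\geq2$ and a finite set $\cS$ of non-abelian finite simple groups, all of whose conjugacy classes have at most $c$ elements. Let $r=q(2n+1)$, where $n$ will be large.

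Let $P$ be a sphere with $r$ holes. Its fundamental group has standard generators $y_1,\ldots,y_r$ with product $1$, so homomorphisms $t\colon\pi_1P\to S$ are tuples with product $1$. Divide the positions into $q$ consecutive blocks of length $2n+1$. A tuple in a group $S\in\cS$ is \emph{balanced} if, for each $j$, the entries of its $j$th block lie alternately in some class $C_j$ and in $C_j^{-1}$. A balanced tuple is \emph{large} if it generates $S$ and $|C_j|=c$ for all $j$. Otherwise it is \emph{small}.

Number the entries within each block from $1$ to $2n+1$. Let $U_+$ be the set of tuples in groups of $\cS$ which satisfy $t_{2i-1}t_{2i}=1$ in every block, for $1\leq i\leq n$. Define $U_-$ likewise by $t_{2i}t_{2i+1}=1$.

Let $\cB$ be the mapping class group of $P$, fixing pointwise both $\partial P$ and a disc around the basepoint. It is generated by Dehn twists, and it acts on tuples through its surjection onto the pure braid group. Let $e_i$ be the standard arc from the basepoint to the $i$th hole. For $\beta\in\cB$ set $w_i(\beta)=\beta(e_i)e_i^{-1}\in\pi_1P$. Then
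\begin{equation}\label{E:w}
\beta(y_i)=w_i(\beta)\,y_i\,w_i(\beta)^{-1},\qquad w_i(\beta\beta')=\beta\bigl(w_i(\beta')\bigr)\,w_i(\beta).
\end{equation}
Say that $\beta$ is \emph{invisible} to a homomorphism $t$ of $\pi_1P$ if $t(w_i(\beta))=1$ for all $i$. In particular $\beta$ then fixes $t$.

\begin{lem}\label{L:braid}
For large $n$, there is a $\beta\in\cB$ which:
\begin{enumerate}
\item is invisible to all small tuples, and to all homomorphisms to abelian groups;
\item takes no large tuple of $U_-$ into $U_+$.
\end{enumerate}
\end{lem}

\begin{proof}
The number of choices of $S$ and of the classes $C_j$ does not depend on $n$. A small tuple either has some $|C_j|<c$, or lies in a proper subgroup of $S$. A proper subgroup contains no whole nontrivial conjugacy class of $S$. Hence the number of small tuples is
\[O\bigl(c^r(1-1/c)^{2n+1}\bigr)=o(c^r).\]
The number of large tuples in $U_+\cup U_-$ is $O(c^{q(n+1)})$, which is also $o(c^r)$.

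Each class which occurs in a large tuple occurs at least $n$ times. So Proposition \ref{P:RV} divides the large tuples, modulo automorphisms, into sets $\Omega$ of size at least $\delta c^r$, with $\delta$ independent of $n$. Pure braids form a normal subgroup of index at most $r!$ among the braids of that proposition. The image of $\cB$ therefore contains $\Alt(\Omega)$, for each $\Omega$.

Let $\cB'$ be the kernel of the action of $\cB$ on small tuples. Its index is at most the factorial of their number, which is less than $|\Alt(\Omega)|$. So its image is a nontrivial normal subgroup of the image of $\cB$, and contains $\Alt(\Omega)$. Let $e=\prod_{S\in\cS}|S|$, let $\cB''$ be generated by the $e$th powers of elements of $\cB'$, and let $\cB_0=[\cB'',\cB'']$. For large $n$, the $e$th powers generate $\Alt(\Omega)$, so the image of $\cB_0$ is exactly $\Alt(\Omega)$.

By \eqref{E:w}, the map $\beta\mapsto t(w_i(\beta))$ is an anti-homomorphism on the stabilizer of $t$. It follows that $\cB''$ is invisible to small tuples. A homomorphism to an abelian group is fixed by all of $\cB$, so commutators are invisible to it. Thus every element of $\cB_0$ satisfies (1).

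Group the sets $\Omega$ into families according to the kernel of $\cB_0\to\Alt(\Omega)$. Isomorphisms between alternating groups of degree greater than $6$ come from bijections, so we can identify the sets in each family $\cB_0$--equivariantly. Surjections onto non-abelian simple groups with distinct kernels are jointly surjective. Hence $\cB_0$ realizes any choice of one even permutation for each family. In a given family, let $A_\pm\subset\Omega$ be the union of the images of the large tuples of $U_\pm$. Both sets have size $o(|\Omega|)$, so some even permutation moves $A_-$ off $A_+$. An element of $\cB_0$ which realizes these permutations satisfies (2).
\end{proof}

\subsection{Removing one lift}\label{SS:onelift}

Write $c(H)$ for the size of the largest conjugacy class of $S_H$. We describe a procedure with the following input and output.

\begin{description}
\item[Input] A $G$--coloured knot, and a lift $\phi_0$ of its colouring to some $H_0\in\cE$.
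\item[Output] A sequence of null-twists which preserves all defects, lowers the number of lifts to $H_0$, and does not raise the number of lifts to any $H\in\cE$ with $c(H)\leq c(H_0)$.
\end{description}

Set $c=c(H_0)$ and $\cS=\{S_H\mid c(H)\leq c\}$.

\subsubsection*{Step 1: Place a handlebody}
List the elements of a class of size $c$ in $S_{H_0}$, followed by their inverses in reverse order. This gives generators $x_1,\ldots,x_q$ of $S_{H_0}$ with product $1$. The kernel of $H_0\to G$ is perfect, so it is the image of $[\ker\rho,\ker\rho]$ under $\phi_0$. Choose $z_1,\ldots,z_q\in[\ker\rho,\ker\rho]$ with product $1$, such that $\phi_0(z_j)$ has first coordinate $x_j$.

Let $\Theta\subset S^3$ be the planar graph with two vertices joined by $q$ edges. Its exterior $W$ is a handlebody, whose group is generated by the meridians of the edges, subject only to their product being $1$. Regard $W$ as a thin neighbourhood of a wedge of circles, lying in a ball disjoint from $K$. Push fingers of these circles across $K$. Since the meridians of $K$ generate $\pi$, this isotopy of $W$ in $S^3$ can be chosen so that $W\subset E$ and the $j$th generator of $\pi_1W$ represents $z_j$.

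\subsubsection*{Step 2: Reglue}
Take $n$ and $\beta$ from Lemma \ref{L:braid}. Take a sphere $\Sigma$ which meets each edge of $\Theta$ once, and add $n$ zigzags to each edge so that it meets $\Sigma$ in $2n+1$ points. Then $P=\Sigma\cap W$ is a sphere with $r$ holes. It divides $W$ into pieces $W_+$ and $W_-$, and the relations which define $U_\pm$ hold in $\pi_1W_\pm$.

Cut $E$ along $P$ and reglue by $\beta$, so that a tuple $t$ seen from $W_-$ becomes $\beta\cdot t$ seen from $W_+$. Call the result $E_\beta\supset W_\beta$.

Write $\beta$ as a product of Dehn twists. The regluing is then $\pm1$ surgery around curves on distinct parallel copies of $P$ \cite{Lic}. These curves lie on disjoint parallel copies of $\Sigma$, so they form a $\pm1$--framed unlink in $S^3$. All loops in $W$ lie in $\ker\rho$ and have linking number zero with $K$. Thus $E_\beta$ is the exterior of a $G$--coloured knot in $S^3$, obtained from $(K,\rho)$ by null-twists.

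\subsubsection*{Step 3: Compare homomorphisms}
Let $Y$ be $E$ cut open along $P$. Its boundary contains two copies $P_\pm$ of $P$ which meet along $\partial P$. The group $\pi_1E$ is the quotient of $\pi_1Y$ by the relations $e_+=e_-$, for all arcs $e$ in $P$ with endpoints on $\partial P$. The group $\pi_1E_\beta$ is the quotient by the same relations with $\beta(e)$ in place of $e$ on one side. The loop $\beta(e)e^{-1}$ is a product of conjugates of the $w_i(\beta)^{\pm1}$. Therefore:

\begin{itemize}
\item[$(*)$] Homomorphisms of $\pi_1E$ and of $\pi_1E_\beta$, to whose restrictions to $P$ the class $\beta$ is invisible, are in bijection. Corresponding homomorphisms agree on $\pi_1Y$, and so have the same image.
\end{itemize}

Cocycles with values in $V$ are homomorphisms to $V\rtimes G$ over the colouring. On $P$ they take values in the abelian group $V$. By $(*)$ and Lemma \ref{L:braid}, the manifolds $E$ and $E_\beta$ have equally many cocycles, and so they have the same defects.

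Now let $\phi\colon\pi_1E_\beta\to H$ be a lift, where $c(H)\leq c$. It takes $\pi_1W_\beta$ into a power of $S_H$. Let $t$ be the tuple given by any one coordinate of $\phi$ on $P$, seen from $W_-$. Then $t\in U_-$ and $\beta\cdot t\in U_+$. Corresponding entries of $t$ and of $\beta\cdot t$ are conjugate, so $t$ is balanced. By Lemma \ref{L:braid}(2) it is small.

So $\beta$ is invisible to every coordinate of $\phi$. By $(*)$, the lifts to $H$ for $E_\beta$ inject into those lifts for $E$ all of whose coordinates on $P$ are small. The lift $\phi_0$ is not among these. Indeed, the $j$th block of its first coordinate is $(x_j,x_j^{-1},\ldots,x_j)$, so that tuple is large. This is the required output.

\subsection{Proof of Proposition \ref{P:nonabelian}}

There are finitely many lifts to each member of $\cE$. Take the values $c$ of $c(H)$ in increasing order. For each one, repeat the procedure of Section \ref{SS:onelift} until there is no lift to any $H$ with $c(H)\leq c$. This terminates, since each repetition lowers the total number of such lifts.\qed

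\section{The finite quotients of knot groups}\label{S:main}

\subsection{Base-knots}

\begin{thm}\label{T:surgery}
Let $(K,\rho)$ be a $G$--coloured knot, with $G$ finite. Let $\cV$ be a finite set of nontrivial simple $G$--modules closed under duality, and let $\cE$ be as in Section \ref{S:nonabelian}. The following are equivalent:
\begin{enumerate}
\item $(K,\rho)$ is related by null-twists to a coloured knot which has $d_V=0$ for all $V\in\cV$, and which has no surjective lift to a member of $\cE$.
\item The marking induced by $(K,\rho)$ satisfies \textup{(C1)}, \textup{(C3)}, and \textup{(C4)} for all $V\in\cV$.
\end{enumerate}
\end{thm}

\begin{proof}
Null-twists preserve the marking, so (1) implies (2) by Lemma \ref{L:defect} and Corollary \ref{C:parity}. If (2) holds, then $d_V$ is even for each even $V\in\cV$, by Corollary \ref{C:parity}. Apply Proposition \ref{P:abelian} and then Proposition \ref{P:nonabelian}.
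\end{proof}

\subsection{Colourings by groups of bounded order}

Call a simple $G$--module $V$ \emph{$N$--bounded} if $|V||\bar G|\leq N$, where $\bar G$ is the image of $G$ in $\operatorname{Aut}(V)$. There are finitely many such modules, and they are closed under duality. If $G=\Gamma_N$, then a cocycle of $\Gamma$ with values in such a module factors through $G$, because it defines a homomorphism to $V\rtimes\bar G$.

\begin{thm}\label{T:finite}
Let $G$ be a finite group with $G_N=G$, and let $(m,l,\tau)$ be a marking of $G$. There is a knot in $S^3$ with $\pi_N\cong G$ as marked groups if and only if:
\begin{enumerate}
\item the marking is admissible;
\item \textup{(C1)}, \textup{(C3)}, and \textup{(C4)} hold for every $N$--bounded $V$;
\item \textup{(C2)} holds for every nonzero $\alpha\in H^2(G;V)$ which is inflated from a quotient $Q$ of $G$, where $V$ is a simple $Q$--module and $|V||Q|\leq N$.
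\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $G=\pi_N$. Lemma \ref{L:realize} gives (1). All $N$--bounded modules have defect zero, so Lemma \ref{L:defect} and Corollary \ref{C:parity} give (2). Suppose that a class $\alpha$, inflated from $Q$ as in (3), pairs trivially with $H^1(G,T;V^\vee)$. This space equals $H^1(E,T;V^\vee)$, so by duality $\alpha$ vanishes on $\pi$. Then $\pi\to Q$ lifts to the corresponding extension of $Q$ by $V$. That extension has order at most $N$, so the lift factors through $G$. Hence $\alpha=0$ in $H^2(G;V)$, which proves (3).

Conversely, assume (1)--(3). Let $\cV$ be the set of nontrivial $N$--bounded modules. Let $\cE$ be the set of fibre products $G\times_QQ'\to G$, where $|Q'|\leq N$, where $Q$ is the quotient of $Q'$ by a non-abelian minimal normal subgroup, and where $G\to Q$ is any surjection. By Lemma \ref{L:realize} and Theorem \ref{T:surgery}, some $G$--coloured knot $(K,\rho)$ induces the given marking, has $d_V=0$ for all $V\in\cV$, and has no surjective lift to a member of $\cE$. A trivial $N$--bounded module $\F_p$ also has defect zero, since (C1) gives $\dim H^1(G;\F_p)\geq1=\dim H^1(\pi;\F_p)$.

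We claim that every surjection $\phi\colon\pi\to Q'$ with $|Q'|\leq N$ factors through $\rho$. Since $G_N=G$, this will show that $\pi_N=G$. Take a counterexample with $|Q'|$ least. Let $A$ be a minimal normal subgroup of $Q'$, and let $Q=Q'/A$. Then $\pi\to Q$ factors through $G$. So $\phi(\ker\rho)$ is a nontrivial normal subgroup of $Q'$ contained in $A$, and it equals $A$. It follows that $(\rho,\phi)$ maps $\pi$ onto $G\times_QQ'$. By the choice of $\cE$, the group $A$ is abelian, and hence it is an $N$--bounded simple module $V$.

Let $\alpha\in H^2(G;V)$ be inflated from the class of the extension $Q'\to Q$. It vanishes on $\pi$ because $\phi$ exists. As $\tau$ comes from $E$, we have $\langle\alpha\smile x,\tau\rangle=0$ for all $x$, so $\alpha=0$ by (3). Thus $G\to Q$ lifts to a homomorphism $\psi\colon G\to Q'$. The maps $\phi$ and $\psi\circ\rho$ differ by a cocycle $\pi\to V$, which factors through $G$ because $d_V=0$. So $\phi$ factors through $G$, a contradiction.
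\end{proof}

This answers the question of the preamble. Given two finite lists of finite groups, let $N$ bound their orders. Some knot is coloured by all groups on the first list and by none on the second if and only if some marked group as in Theorem \ref{T:finite} has all of the first and none of the second as quotients. By Lemma \ref{L:fibred}, the knot may then be taken to be fibred.

\subsection{Proof of Theorem \ref{T:profinite}}

Note first that, for $N$--bounded $V$, the spaces in (C1), (C3), and (C4) are the same for $\Gamma$ as for $\Gamma_N$.

Suppose that $\Gamma$ is a limit of knot groups. For each $N$, the markings of $\Gamma_N$ which come from isomorphisms $\pi_N\cong\Gamma_N$ form a nonempty finite set. These sets form an inverse system, and a point of its limit is a marking of $\Gamma$. Each $\Gamma_N$ is normally generated by $m$, maps onto $\Z/N$, and has $l$ in its commutator subgroup. This gives the first condition of the theorem.

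Given $V$, choose $N$ so large that $V$ is an $N$--bounded $\Gamma_N$--module, and that a lift of the action to $\ASp(V)$, if there is one, factors through $\Gamma_N$. Theorem \ref{T:finite} then gives (C1), (C3), and (C4). A class in $H^2(\Gamma;V)$ is inflated from some finite quotient $Q$, and taking $N\geq|V||Q|$ gives (C2).

Conversely, suppose that $\Gamma$ has a marking as in the theorem, and let $G=\Gamma_N$. The abelianization of $\Gamma$ supplies a homomorphism $\Gamma\to G^+$ taking $m$ to $(m,1)$ and $l$ to $(l,0)$, so the marking of $G$ is admissible. Conditions (C1), (C3), and (C4) pass to $G$ for $N$--bounded modules. Let $\alpha\in H^2(G;V)$ be a nonzero class as in Theorem \ref{T:finite}(3). It remains nonzero on $\Gamma$, because a lift of $\Gamma\to Q$ to a group of order at most $N$ would factor through $G$. So (C2) provides a class in $H^1(\Gamma,T;V^\vee)=H^1(G,T;V^\vee)$ which pairs nontrivially with it. By Theorem \ref{T:finite}, there is a knot with $\pi_N\cong\Gamma_N$ as marked groups.\qed

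\section{Applications}\label{S:apps}

\subsection{Existence of knots}

\begin{cor}\label{C:algorithm}
There is an algorithm which, given $N$ and an integer $n_Q$ for each group $Q$ of order at most $N$, decides whether some knot has exactly $n_Q$ colourings by each $Q$.
\end{cor}

\begin{proof}
For such a knot, $\pi_N$ embeds in $\prod_QQ^{n_Q}$. List the subgroups $G$ of this product which have exactly $n_Q$ surjections onto each $Q$, and list their markings. Test each against Theorem \ref{T:finite}. This is a finite computation in the homology of finite groups, except for the values $\varepsilon_V(\tau)$. For an admissible marking, enumerate coloured knot diagrams until one induces it, which happens by Lemma \ref{L:realize}. Compute $\varepsilon_V(\tau)$ from that knot.
\end{proof}

\begin{cor}\label{C:simple}
Let $S_1,\ldots,S_k$ be pairwise non-isomorphic non-abelian finite simple groups, and let $n_1,\ldots,n_k\geq0$. Some knot group has exactly $n_i$ normal subgroups with quotient $S_i$, for every $i$.
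\end{cor}

\begin{proof}
The group $G=\prod_iS_i^{n_i}$ has this property. It is normally generated by one element, so it colours a knot \cite{GA,Joh}. Apply Proposition \ref{P:nonabelian} to the projections $G\times S_i\to G$. Afterwards, every $S_i$--colouring factors through $G$.
\end{proof}

The next corollary shows that, among homology spheres, colourings by groups of order at most $N$ see nothing of $S^3$ beyond the absence of small quotients of its fundamental group.

\begin{cor}
Let $X$ be the exterior of a knot in an integral homology sphere $M$. If $\pi_1M$ has no nontrivial quotient of order at most $N$, then there is a knot in $S^3$ with $\pi_N\cong(\pi_1X)_N$ as marked groups.
\end{cor}

\begin{proof}
Let $G=(\pi_1X)_N$. Its simple quotients have order at most $N$, and one in which $m$ is trivial would be a quotient of $\pi_1M$. So $m$ normally generates $G$. Admissibility, (C1), and (C2) now follow exactly as in the first paragraph of the proof of Theorem \ref{T:finite}. Choose a coloured knot in $S^3$ with the same marking. By Lemma \ref{L:glue}, its defects at even $N$--bounded modules have the parity of those of $X$, which are zero. Corollary \ref{C:parity} gives (C3) and (C4), so Theorem \ref{T:finite} applies.
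\end{proof}

\subsection{Forced colourings}

\begin{example}
Let $G=S_3$ act on $V=\F_2^2$. For an $S_3$--coloured knot, $m$ is a transposition and $l=1$. We have $H^1(G;V)=0$, while $H^1(G,T;V)\cong V^m$ has dimension $1$. So (C1) fails and $d_V>0$, and the colouring lifts onto $V\rtimes S_3=S_4$. This recovers Perko's theorem \cite{Per}.
\end{example}

\begin{example}
Let $p$ be an odd prime and let $G=\SL_2(\F_p)$ act on $V=\F_p^2$. Suppose that the trace of $m$ is not $2$. Then $H^1(T;V)=0$, so $H^1_\lambda(\pi;V)=H^1(\pi;V)$. If $V^l$ is a line then $m$ acts on it by $-1$, so in all cases $\det(-m\mid V^l)=1$. By Proposition \ref{P:sign}, $\dim H^1(\pi;V)$ is even. Also $H^1(G;V)=0$, because $-1$ is central in $G$. Therefore a knot coloured by $\F_p^2\rtimes\SL_2(\F_p)$, with a meridian whose linear part has trace different from $2$, is also coloured by $(\F_p^2\oplus\F_p^2)\rtimes\SL_2(\F_p)$.
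\end{example}

\section{Additional questions}\label{S:questions}

\begin{enumerate}
\item Corollary \ref{C:algorithm} needs the number of colourings by every group of order at most $N$, since this bounds the size of $\pi_N$. Is existence still decidable when only a list of required groups and a list of forbidden groups are given?
\item We compute $\varepsilon_V(\tau)$ from a manifold which realizes the marking. Is there a closed formula for it, comparable to the determinant in (C3)?
\item Which of the groups of Theorem \ref{T:finite} occur for knots of unknotting number one? Base-knots of this kind are the ones wanted in \cite{Mos} for the construction of quantum invariants.
\end{enumerate}

\end{document}
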